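\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
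\newcommand{\SD}{\slashed{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[The Dirac class on Lipschitz four-manifolds]{The Atiyah--Singer Dirac class and Rochlin's theorem on Lipschitz four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed spin Lipschitz four-manifold carries a real
$K$-homology class obeying the index formula of the Atiyah--Singer Dirac
operator. In particular its signature is divisible by $16$, and it becomes
smoothable after connected sum with copies of $S^2\times S^2$. No such class
exists in general in higher dimensions. The proof uses the stability of the
Hodge--Dirac operator under $L^\infty$ perturbations of the metric, Mather's
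acyclicity argument, and the bifurcation of $\Sp(1)$ instantons into $\Sp(2)$
instantons on spheres with measurable metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove that the index of the Atiyah--Singer Dirac operator
survives on four-manifolds whose changes of coordinates are only bi-Lipschitz.
On a closed smooth spin four-manifold $X$, this operator has index
$-\sigma(X)/8$, where $\sigma$ is the signature. The operator is quaternionic
linear, so the index is even, and one obtains Rochlin's congruence \cite{Ro}
\begin{equation}\label{eq:rochlin}
 \sigma(X)\equiv 0 \pmod{16}.
\end{equation}
Our main application, Theorem \ref{thm:app}, produces a class in $KO_4(X)$ with
the same index formula on every closed spin Lipschitz four-manifold, and with it
\eqref{eq:rochlin}.

Our starting point is the paper \cite{BMR} by Bandara, McIntosh and Ros\'en. They
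show that the Atiyah--Singer operator is Riesz continuous under $L^\infty$
perturbations of the metric, subject to a Lipschitz bound on the perturbation.
For the Hodge--Dirac operator no such bound is needed, by the work of Axelsson,
Keith and McIntosh \cite{AKM}. The question is raised in \cite{BMR} whether the
Atiyah--Singer operator exists at all for \emph{rough} metrics, those with
bounded measurable coefficients.

Hodge theory for rough metrics is invariant under bi-Lipschitz maps, and Teleman
\cite{Te} developed it on arbitrary Lipschitz manifolds. The problem of doing the
same for the Dirac operator is discussed by Sullivan in \cite{Su2}. Whatever
definition is used, it should yield a real $K$-homology class whose character is
given by the $\hat A$-class. In dimensions at most three such a class exists,
since the manifolds are smoothable. In dimensions at least five all topological
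manifolds are Lipschitz, by Sullivan \cite{Su1}, and the class need not exist; see
Remark \ref{rem:high}. We settle the remaining dimension.

The closest earlier work is that of Donaldson and Sullivan \cite{DS}. They
extended instanton theory to quasiconformal, and hence to Lipschitz,
four-manifolds, and deduced that some topological four-manifolds admit no such
structure. An example is Freedman's spin manifold $E_8$ of signature $8$. The
restrictions on intersection forms obtained in this way say nothing about
$E_8\# k(S^2\times S^2)$ for large $k$. As far as we know, the validity of
\eqref{eq:rochlin} for Lipschitz manifolds has remained open since then. Note that
a proof has to use something special to dimension four, because $E_8\times S^1$
is a Lipschitz manifold. Our result shows that none of the manifolds
$E_8\# k(S^2\times S^2)$ is Lipschitz.

The idea of the proof is that a moduli space of instantons is cut out by a smooth
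Fredholm equation even when the metric is rough. We first replace the tangent
microbundle of $X$ by a bundle of Lipschitz four-spheres with discrete structure
group. The centred instantons of charge one on its fibres then form a smooth spin
four-manifold $Z$, which maps to $X$ with degree one. The index theorem expresses
$\sigma(Z)$ through $\sigma(X)$ and one unknown characteristic number of the
universal instanton bundle.

On round spheres this number is determined by a Weitzenb\"ock formula, which shows
that the Hodge--Dirac operator coupled to an instanton is invertible. A rough
metric has no curvature, and this argument is lost. Our substitute is the main
point of the paper. The points of $Z$ at which the coupled operator has a kernel
are the ends of a compact one-dimensional space of $\Sp(2)$ instantons. They
therefore cancel, and this forces $\sigma(Z)=\sigma(X)$.

Several ingredients are borrowed. The analysis in \S\ref{sec:inst} is in
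substance that of \cite{DS}. We give proofs because we need it in families and for
$\Sp(2)$, and because on the sphere they are short. The passage to discrete
structure groups follows Mather \cite{Ma} and Segal \cite{Se}. Counting reducible
connections as ends of a moduli space goes back to Donaldson \cite{Do}. Related
uses of a larger gauge group occur in Pidstrigach and Tyurin \cite{PT} and in
Boden and Herald \cite{BH}, and the blow-up that we use is modelled on that of
Kronheimer and Mrowka \cite{KrM}.

We stress that we construct a $K$-homology class, by pushing forward the Dirac
operator of $Z$. We do not construct a differential operator on a spinor bundle of
$X$ out of a given rough metric. We also make no claim about manifolds which are
only quasiconformal, or about the stable smoothability of manifolds which are not
spin.

The paper is organised as follows. In \S\ref{sec:setup} we define the index of
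the Hodge--Dirac operator for families of rough metrics and state our main
theorem, Theorem \ref{thm:main}, which concerns bundles of Lipschitz spheres. In
\S\ref{sec:app} we apply it to Lipschitz four-manifolds. The rest of the paper is
independent of \S\ref{sec:app}. We develop the instanton theory in
\S\ref{sec:inst}, reduce the main theorem to an index identity in
\S\ref{sec:red}, and prove this identity in \S\ref{sec:id}.

\section{Setup and the statement of the main theorem}\label{sec:setup}

\subsection{Notation}

The signature and the Euler characteristic are denoted by $\sigma$ and $\chi$. A
topological manifold is \emph{spin} if $w_1=w_2=0$. The sphere $S^4$ is the unit
sphere in $\R^5$. Vector bundles carry fibre metrics, which all connections
preserve. The Chern classes of a quaternionic bundle are those of the underlying
complex bundle, and its \emph{charge} over $S^4$ is $c_2[S^4]$. The Chern
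character of a real bundle is that of its complexification, so that $\ch_2=p_1$.
Pullbacks of cohomology classes from the base of a bundle are usually left
implicit. Constants in estimates $\lesssim$ do not depend on the section being
estimated.

\subsection{Lipschitz manifolds and flat bundles}

A \emph{Lipschitz manifold} has an atlas with locally bi-Lipschitz transition
maps. Such maps preserve forms with $L^p$ coefficients and commute with $d$. A
\emph{rough metric} is a measurable Riemannian metric which is locally comparable
to the Euclidean one in these charts. On an oriented four-manifold it splits the
two-forms as $\Lambda^+\oplus\Lambda^-$. We write $\omega^\pm$ for the components
of $\omega$, and $d^\pm a=(da)^\pm$.

\begin{definition}
Let $M$ be a closed oriented Lipschitz four-manifold and $B$ a finite complex. A
\emph{flat Lipschitz bundle} $\pi:\Sigma\to B$ with fibre $M$ is a fibre bundle
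with an atlas of trivialisations, called \emph{flat charts}, whose transition
functions are locally constant and take values in the orientation preserving
bi-Lipschitz homeomorphisms of $M$.

An open set $N\subset\Sigma_1$ is \emph{shared} by two such bundles
$\Sigma_1,\Sigma_2$ over $B$ if we are given a fibre preserving open embedding
$N\to\Sigma_2$ which, in flat charts, is locally of the form
$(b,x)\mapsto(b,\iota(x))$ with $\iota$ bi-Lipschitz and orientation preserving.
\end{definition}

A family of objects on the fibres is called continuous, or smooth, if it is so in
flat charts as a map from the base into the relevant Banach space. Since the
transition functions are locally constant, this does not depend on the chart.

Partitions of unity on $B$ give families of rough metrics which are continuous in
$L^\infty$, and smooth if $B$ is a smooth manifold. They also give uniform
approximations of continuous functions on $\Sigma$ by continuous families of
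Lipschitz functions. Hence every vector bundle on $\Sigma$ is isomorphic to the
range of a continuous family $P$ of Lipschitz orthogonal projections, and
isomorphisms between such bundles can be taken Lipschitz. The fibrewise connection
$Pd$ has connection form and curvature in $L^\infty$. We call connections with
this property \emph{bounded}. They form a convex set.

\subsection{The index of the Hodge--Dirac operator}\label{sec:index}

Let $M$ carry a rough metric. Teleman \cite{Te} proved that the Hodge theorem
holds on $M$, and that the space of one-forms with $a,da,d^*a\in L^2$ embeds
compactly in $L^2$. By Stokes' theorem $\|d^+a\|_2=\|d^-a\|_2$. It follows that
\[
 \delta=d^*\oplus d^+ ,
\]
which is one half of the Hodge--Dirac operator, is Fredholm on this domain. Its
kernel is $H^1(M;\R)$ and its cokernel is $H^0\oplus H^+$, so
$\ind\delta=-(\chi+\sigma)/2$. If $A$ is a bounded connection on a bundle $V$,
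then $\delta_A=d_A^*\oplus d_A^+$ is Fredholm too. Indeed, after adding a
complement to $V$, it differs from a sum of copies of $\delta$ by a bounded
operator on $L^2$.

The domain of $\delta_A$ moves with the metric. To work with bounded operators we
put
\[
 \cH^0=W^{1,2}(V),\qquad
 \cH^1=\{a\in L^2(\Lambda^1\otimes V): d_Aa\in L^2\},\qquad
 \cH^2=L^2(\Lambda^+\otimes V).
\]
A \emph{gauge fixing} is a bounded operator $T:\cH^1\to\cH^0$ such that $Td_A-I$
is compact. One example is $(I+d_A^*d_A)^{-1}d_A^*$. It is norm continuous under
$L^\infty$ perturbations of the metric and of the connection, by the Lax--Milgram
lemma. Set
\[
 D_T=T\oplus d_A^+:\cH^1\to\cH^0\oplus\cH^2 .
\]
In the splitting $\cH^1=d_A\cH^0\oplus\ker d_A^*$ this operator is triangular
modulo compact operators, since $d_A^+d_A=F_A^+$ is compact on $\cH^0$. Its
diagonal entries are Fredholm, and $\ind D_T=\ind\delta_A$.

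For a vector bundle $V$ on a flat Lipschitz bundle $\Sigma\to B$ we thus obtain a
norm continuous family of Fredholm operators. Its index bundle is denoted by
$\Ind V$. It lies in real, complex or quaternionic $K$-theory of $B$, according to
the type of $V$. All choices range over convex sets, so $\Ind V$ depends only on
$V$. The map $\Ind$ is additive, commutes with pullback in $B$ and with change of
scalars, and satisfies $\Ind(\pi^*\xi\otimes V)=\xi\otimes\Ind V$.

If the fibre is $S^4$, then the trivial line bundle has index bundle $-1$, the
cokernel being the constants. On a single sphere we may deform all data to smooth
ones, and the index theorem (see \cite{AHS}) gives, for complex $V$,
\begin{equation}\label{eq:sphere}
 \ind\delta_A=-\rk V-2\ch_2(V)[S^4].
\end{equation}

The next lemma is proved by the usual rotation argument; compare
\cite[\S7.1]{DK}.

\begin{lemma}[Excision]\label{lem:exc}
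Let $N$ be shared by $\Sigma_1$ and $\Sigma_2$, and let $W\in K_c(N)$ be a
compactly supported class. Then the extensions of $W$ by zero to $\Sigma_1$ and to
$\Sigma_2$ have the same index in $K(B)$.
\end{lemma}

\begin{proof}
Write $W=V-\C^r$, where $V$ and its connection are trivialised outside a compact
set $N'\subset N$. Let $V_j$ be the extension of $V$ to $\Sigma_j$. Choose a
continuous family of Lipschitz functions $t$, compactly supported in $N$ and equal
to $\pi/2$ near $N'$. Choose metrics on the two bundles which agree on the support
of $t$.

Over $N$ put $J(v,w)=(-w,v)$. Then $R=\cos t+J\sin t$ takes pairs of sections of
$V_1$ over $\Sigma_1$ and of $\C^r$ over $\Sigma_2$ isometrically onto pairs of
sections of $\C^r$ over $\Sigma_1$ and of $V_2$ over $\Sigma_2$. If $d_A$ and
$d_{A'}$ are the covariant derivatives on these two spaces of pairs, then
$R^{-1}d_{A'}R=d_A+J\,dt\wedge$.

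The operators $d_A+sJ\,dt\wedge$, $0\le s\le1$, differ from $d_A$ by bounded
multiplications, and their square is $F_A$. The construction of $D_T$ therefore
applies to them and gives a homotopy of Fredholm families. Hence
$\Ind_{\Sigma_1}V_1+\Ind_{\Sigma_2}\C^r=\Ind_{\Sigma_1}\C^r+\Ind_{\Sigma_2}V_2$.
\end{proof}

\subsection{The main theorem}

We consider a flat Lipschitz bundle $\pi:\Sigma\to Y$ with fibre $S^4$, under the
following hypotheses.
\begin{enumerate}[({A}1)]
\item\label{A1} $Y$ is a closed, connected, oriented, stably parallelisable smooth
four-manifold.
\item\label{A2} There is a continuous map $h:\Sigma\to S^4$ which has degree one on
each fibre.
\end{enumerate}
By \ref{A2}, the map $(\pi,h):\Sigma\to Y\times S^4$ is a fibre homotopy
equivalence. Let $u\in H^4(\Sigma)$ be the pullback under $h$ of the positive
generator, and let $L$ be the pullback of the quaternionic line bundle of charge
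one. Then $u^2=0$ and $\ch L=2-u$. We define
\begin{equation}\label{eq:theta}
 \theta=\ch_2(\Ind L)\in H^4(Y;\Q).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\Sigma\to Y$ be a flat Lipschitz bundle with fibre $S^4$ satisfying \ref{A1}
and \ref{A2}. Then there exist a closed smooth spin four-manifold $Z$ and a map
$Z\to Y$ of degree one such that
\[
 \sigma(Z)=2\,\theta[Y].
\]
\end{theorem}

The proof occupies \S\S\ref{sec:inst}--\ref{sec:id}. We record here that $\theta$
governs all index bundles on $\Sigma$.

\begin{lemma}\label{lem:formula}
Let $\Sigma_B$ be the pullback of $\Sigma$ to a finite complex $B$.
\begin{enumerate}[(i)]
\item If $W\in K(\Sigma_B)$ and $\ch W=\alpha-u\beta$ with
$\alpha,\beta\in H^*(B;\Q)$, then
\[
 \ch\Ind W=-\alpha+(2+\theta)\beta .
\]
\item If a real bundle $V$ on $\Sigma_B$ is orientable, respectively spin, then so
is $\Ind V$.
\end{enumerate}
\end{lemma}

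\begin{proof}
(i) The classes $1$ and $L-2$ are a basis of $K(\Sigma_B)$ over $K(B)$, and
$\ch(L-2)=-u$. We have $\Ind 1=-1$. The class $\Ind L$ is quaternionic, and has
rank zero by \eqref{eq:sphere}. Hence $\ch\Ind(L-2)=2+\theta$, and the formula
follows by linearity.

(ii) We may assume that $B$ is connected and of dimension at most two. Since
$\pi_5(BO)=\pi_6(BO)=0$, we have $KO(B\times S^4)=KO(B)\oplus\Z$, the second
summand being generated by $L_\R-4$. Thus $V=\pi^*\xi+k(L_\R-4)$ and
\[
 \Ind V=-\xi+k\bigl((\Ind L)_\R+4\bigr).
\]
Quaternionic bundles over $B$ are trivial, so $\Ind V$ is stably equal to $-\xi$.
Finally, $\xi$ is stably the restriction of $V$ to a section of $\Sigma_B$.
\end{proof}

\section{Applications to the Atiyah--Singer Dirac operator}\label{sec:app}

\begin{theorem}\label{thm:app}
Let $X$ be a closed connected spin Lipschitz four-manifold. Then there exist a
closed smooth spin four-manifold $Z$ with $\sigma(Z)=\sigma(X)$ and a map
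$\phi:Z\to X$ of degree one. Consequently:
\begin{enumerate}[(i)]
\item $\sigma(X)\equiv0\pmod{16}$.
\item The class $[\SD_X]=\phi_*[\SD_Z]\in KO_4(X)$ satisfies, for every complex
vector bundle $V$ on $X$,
\[
 \langle[\SD_X],V\rangle=\ch_2(V)[X]-\tfrac18\sigma(X)\rk V .
\]
\item There is a quaternionic line bundle $S^+$ on $X$ such that, for every rough
metric on $X$ and every bounded connection $A$ on $V$,
\[
 \ind\delta_A=-\langle[\SD_X],S^+\otimes V\rangle .
\]
\end{enumerate}
\end{theorem}

Part (iii) is the counterpart of the familiar fact that on a smooth spin manifold
$\delta$ is the Dirac operator twisted by half spinors.

For closed spin topological four-manifolds, the Kirby--Siebenmann invariant is
$\sigma/8$ modulo $2$. Its vanishing implies smoothability after connected sum with
copies of $S^2\times S^2$; see \cite[\S\S8.6, 10.2]{FQ}. This gives the following.

\begin{corollary}
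A closed connected spin Lipschitz four-manifold $X$ has vanishing
Kirby--Siebenmann invariant, and $X\#k(S^2\times S^2)$ is smoothable for large
$k$. None of the manifolds $E_8\#k(S^2\times S^2)$, $k\ge0$, admits a Lipschitz
structure.
\end{corollary}

\begin{remark}\label{rem:high}
For $n\ge5$ the spin manifold $X=E_8\times T^{n-4}$ is Lipschitz by \cite{Su1}.
Suppose that a class in $KO_n(X)$ had character $\hat A(X)\cap[X]$. Pairing it with
the top class in $KO^{n-4}(T^{n-4})$ would give an element of $KO_4(\mathrm{pt})$
with complex index $\pm1$. But all such elements have even complex index. Hence
the Dirac class exists on all closed spin Lipschitz $n$-manifolds precisely when
$n\le4$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:app}]
In Proposition \ref{prop:flat} we construct a bundle $\Sigma\to Y$ satisfying
\ref{A1} and \ref{A2}, together with a map $f:Y\to X$ of degree one. In
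Proposition \ref{prop:theta} we show that $2\theta[Y]=\sigma(X)$. Theorem
\ref{thm:main} then provides $Z$, and $\phi$ is the composition $Z\to Y\to X$.

Parts (i) and (ii) follow from Rochlin's theorem and the index theorem on $Z$. For
(iii), note that $\chi(X)$ is even since $\sigma(X)$ is. Let $S^+$ be the
quaternionic line bundle with $c_2(S^+)[X]=-(2\chi(X)+3\sigma(X))/4$, and compare
(ii) with \eqref{eq:indX} below.
\end{proof}

For the rest of this section $X$ is as in Theorem \ref{thm:app}.

\subsection{A flat model for the tangent microbundle}

The first lemma is the argument of Kervaire and Milnor \cite{KM}.

\begin{lemma}\label{lem:framed}
The tangent spherical fibration of $X$ is stably trivial, and $[X]$ is in the image
of the framed bordism group $\Omega_4^{\rm fr}(X)$.
\end{lemma}

\begin{proof}
The spaces $BO$ and $B\mathrm{Top}$ have the same homotopy groups up to degree
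three \cite{KS}. As $X$ is spin, its stable normal microbundle $\nu$ is trivial on
the complement of a point. So $\nu$ is pulled back from $S^4$ by a map of degree
one. The Thom spectrum of this bundle on $S^4$ is $S^0\cup_\kappa e^4$, where
$\kappa\in\pi_3^s$ classifies its spherical fibration. The Pontryagin--Thom
collapse $S^4\to X^\nu\to S^0\cup_\kappa e^4$ has degree one on the top cell, so
$\kappa=0$. Thus $X^\nu$ is the suspension spectrum of $X_+$, and the collapse is a
framed bordism class with Hurewicz image $\pm[X]$.
\end{proof}

Let $\Gamma$ be the discrete group of orientation preserving bi-Lipschitz
homeomorphisms of $S^4$. A \emph{disc} in $X$ is the image of the open unit ball
under an orientation preserving bi-Lipschitz embedding of a neighbourhood of the
closed ball. For a disc $\Omega$, let $\cE(\Omega)$ be the set of germs along
$\overline\Omega$ of orientation preserving bi-Lipschitz embeddings into $S^4$.

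\begin{lemma}\label{lem:acyclic}
The group $\Gamma$ acts transitively on $\cE(\Omega)$, and the stabilisers have the
integral homology of a point.
\end{lemma}

\begin{proof}
We may take $\Omega$ to be a round ball in $S^4$. The Lipschitz Schoenflies theorem
of Luukkainen and V\"ais\"al\"a \cite[\S7]{LV} holds in all dimensions. It says
that if a bi-Lipschitz embedding of a round sphere of codimension one extends to a
neighbourhood, then it extends to a bi-Lipschitz map of a round ball onto the
closure of either complementary component. Applied to a sphere slightly larger than
$\partial\Omega$, it shows that each germ extends to an element of $\Gamma$. This
is transitivity.

The stabiliser of the inclusion is the group $G$ of compactly supported
bi-Lipschitz homeomorphisms of an open Euclidean ball. We use Mather's infinite
repetition \cite{Ma}, in the form given by Berrick \cite{Be}: a group $G$ is
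acyclic if, for each finitely generated subgroup $G_0$, there are a homomorphism
$\psi:G_0\to G$ and an element $t\in G$ with $\gamma\psi(\gamma)=t^{-1}\psi(\gamma)t$
for all $\gamma\in G_0$.

Choose relatively compact balls $\Omega'\Subset\Omega''$ with $G_0$ supported in
$\Omega'$. Choose $t\in G$ which maps $\Omega''$ by a similarity into
$\Omega''\setminus\Omega'$. The sets $t^i\Omega'$, $i\ge0$, are disjoint, and
conjugation by a similarity preserves Lipschitz constants. Hence
$\psi(\gamma)=\prod_{i\ge1}t^i\gamma t^{-i}$ belongs to $G$ and has the required
property.
\end{proof}

\begin{proposition}\label{prop:flat}
There exist a flat Lipschitz bundle $\Sigma\to Y$ with fibre $S^4$ satisfying
\ref{A1} and \ref{A2}, a map $f:Y\to X$ of degree one, and an open neighbourhood
$N$ of the graph of $f$ which is shared by the product bundle $Y\times X$ and
$\Sigma$.
\end{proposition}

\begin{proof}
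Let $\cP$ be the set of discs, regarded as a category with an arrow
$\Omega\to\Omega'$ when $\Omega\supset\Omega'$. Discs are contractible, so there is
a map $B\cP\to X$ taking each simplex $\Omega_0\supset\dots\supset\Omega_k$ into
$\Omega_0$. Since they form a basis of the topology, this map is a weak homotopy
equivalence; see \cite[\S4]{DI}.

Let $\cQ$ be the category whose objects are the pairs $(\Omega,\iota)$ with
$\iota\in\cE(\Omega)$. An arrow $(\Omega,\iota)\to(\Omega',\iota')$ exists only if
$\Omega\supset\Omega'$, and is then an element $\gamma\in\Gamma$ with
$\gamma\iota=\iota'$ near $\overline{\Omega'}$. This is the Grothendieck
construction of the functor on $\cP$ which assigns to $\Omega$ the action groupoid
of $\Gamma$ on $\cE(\Omega)$. By Thomason's theorem \cite{Th}, $B\cQ$ is the
homotopy colimit of the classifying spaces of these groupoids. They are acyclic by
Lemma \ref{lem:acyclic}. So $B\cQ\to B\cP\to X$ is an isomorphism in integral
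homology, and hence in framed bordism.

By Lemma \ref{lem:framed} there is a manifold $Y$ as in \ref{A1} and a map
$Y\to B\cQ$ whose composition $f:Y\to X$ has degree one. By simplicial
approximation we may assume that $Y\to B\cQ$ is simplicial for an ordered
triangulation of $Y$. Each vertex $v$ then carries an object $(\Omega_v,\iota_v)$,
and each edge $v<w$ carries an element $\gamma_{wv}\in\Gamma$. These elements form
a cocycle for the cover by open stars, and we let $\Sigma$ be the flat bundle that
it defines.

For $y\in Y$, let $v(y)$ be the first vertex of the open simplex containing $y$.
Put
\[
 N=\{(y,x):x\in\Omega_{v(y)}\},
\]
and map $(y,x)\in N$ to the point $\iota_{v(y)}(x)$ in the flat chart over the star
of $v(y)$. The set $N$ contains the graph of $f$. Suppose that $y'$ is close to
$y$, and write $v=v(y)$ and $v'=v(y')$. Then $v'\le v$, so
$\Omega_{v'}\supset\Omega_v$ and $\gamma_{vv'}\iota_{v'}=\iota_v$ on $\Omega_v$.
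Hence $N$ is open and is shared by $Y\times X$ and $\Sigma$.

It remains to verify \ref{A2}. By Kister's theorem \cite{Ki}, $N$ contains an
$\R^4$-bundle representing the pullback of the tangent microbundle of $X$.
Collapsing its complement gives a fibre homotopy equivalence from $\Sigma$ to its
fibrewise one-point compactification. So $\Sigma$ is stably trivial as a spherical
fibration, by Lemma \ref{lem:framed}. Let $SG(5)$ be the monoid of self-maps of
$S^4$ of degree one. The stabilisation $\pi_i(SG(5))\to\pi_i^s$ is bijective for
$1\le i\le3$, and $\pi_4^s=0$. As $\dim Y=4$, it follows that $\Sigma$ is fibre
homotopically trivial.
\end{proof}

\subsection{The index of the flat model}

\begin{proposition}\label{prop:theta}
The bundle in Proposition \ref{prop:flat} satisfies $2\theta[Y]=\sigma(X)$.
\end{proposition}

\begin{proof}
Write $\chi=\chi(X)$ and $\sigma=\sigma(X)$. We first show that on $X$
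\begin{equation}\label{eq:indX}
 \Ind V=-\tfrac12(\chi+\sigma)\rk V-2\ch_2(V)[X].
\end{equation}
The space $K(X)\otimes\Q$ is spanned by $1$, by the differences
$\lambda-\bar\lambda$ for line bundles $\lambda$, and by a class supported in a
disc. For $1$ the formula is Hodge theory. For $\lambda-\bar\lambda$ both sides
vanish, the left one by complex conjugation. For the last class it follows from
Lemma \ref{lem:exc} and \eqref{eq:sphere}.

Next, for $W\in K(Y\times X)$ we have, in terms of the slant product,
\begin{equation}\label{eq:indYX}
 \ch\Ind W=-\ch W\big/\bigl(2[X]+\tfrac12(\chi+\sigma)[\mathrm{pt}]\bigr).
\end{equation}
For products of classes from $K(Y)$ and $K(X)$ this follows from \eqref{eq:indX}.
The remaining K\"unneth components are products of two odd classes. Every integral
class of degree $k=1,3$ on $Y$ is pulled back from $S^k$. These components are
therefore rationally spanned by pullbacks of classes on $S^k\times X$ which vanish
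on the fibres. Their index lies in $\widetilde K(S^k)=0$, and the right hand side
of \eqref{eq:indYX} vanishes as well.

Let $U\in H^4_c(N)$ be the Thom class of the graph of $f$. Since the Chern
character is a rational isomorphism, there are $W\in K_c(N)$ and an integer $k>0$
with $\ch W=-kU$. We compute the index of $W$ in two ways.

In $Y\times X$, the class $U$ is the pullback of the diagonal class under
$f\times\mathrm{id}$, which has degree one. So $U$ evaluates to $1$ on
$Y\times\{\mathrm{pt}\}$, and $U^2[N]=\chi$. By \eqref{eq:indYX},
\[
 \ch_2(\Ind W)[Y]=\tfrac k2(\chi+\sigma).
\]
In $\Sigma$ we have $U=u+\epsilon$ for some $\epsilon\in H^4(Y)$. Then
$U^2=2u\epsilon$, so $\epsilon[Y]=\chi/2$. By Lemma \ref{lem:formula},
\[
 \ch_2(\Ind W)[Y]=k(\epsilon+\theta)[Y]=\tfrac k2\chi+k\,\theta[Y].
\]
The two numbers agree by Lemma \ref{lem:exc}.
\end{proof}

\section{Instantons for rough metrics}\label{sec:inst}

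From now on $\Sigma\to Y$ satisfies \ref{A1} and \ref{A2}. We fix a smooth family
of rough metrics $g_y$ on the fibres, finitely many flat charts covering $Y$, and a
subordinate smooth partition of unity $\rho_i$. After shrinking the charts, all
$g_y$ lie between $C_0^{-1}$ and $C_0$ times the round metric in each of them.

The superscript $+$ always refers to the rough metric. The splitting defined by the
round or the Euclidean metric is indicated by a subscript $0$, and the corresponding
adjoint of $d$ is written $d^\dagger$.

\subsection{Linear estimates}

\begin{lemma}\label{lem:meyers}
There is $q\in(2,4)$, depending only on $C_0$, such that $d^+$ maps
$\{a\in W^{1,q}(S^4):d^\dagger a=0\}$ isomorphically onto $L^q(\Lambda^+)$. Moreover,
in stereographic coordinates, compactly supported $a\in W^{1,q}(\R^4)$ satisfy
\[
 \|\nabla a\|_q\lesssim\|d^\dagger a\|_q+\|d^+a\|_q .
\]
\end{lemma}

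\begin{proof}
The subspace $\Lambda^-$ is the graph of a measurable map
$\mu:\Lambda_0^-\to\Lambda_0^+$ with $|\mu|\le k<1$, where $k$ depends only on
$C_0$. Up to a pointwise isomorphism with uniform bounds, $d^+$ is therefore
$d_0^+-\mu d_0^-$.

On $S^4$ the operator $d_0^+$ is an isomorphism between the spaces in question for
every exponent in $(1,\infty)$. The singular integral $S=d_0^-(d_0^+)^{-1}$ is
bounded on each $L^p$, and is an isometry on $L^2$ by Stokes' theorem. By
interpolation $k\|S\|_{L^q\to L^q}<1$ for $q$ close to $2$. Then
$d_0^+-\mu d_0^-=(I-\mu S)d_0^+$ is invertible. The same argument on $\R^4$ gives
$\|da\|_q\lesssim\|d^+a\|_q$, and the last assertion follows from the
Calder\'on--Zygmund inequality.
\end{proof}

We fix this $q$ and put, for forms with values in a vector bundle,
\[
 \cW^0=W^{1,2q},\qquad \cW^1=\{a\in L^{2q}:da\in L^q\},\qquad \cW^2=L^q(\Lambda^+).
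\]
These spaces are invariant under bi-Lipschitz maps, and smooth sections are dense
in $\cW^0$ and $\cW^1$. The space $\cW^0$ is an algebra which acts on $\cW^1$, and
a connection of class $\cW^1$ has curvature in $L^q$. Since $q>2$, the Sobolev
exponent $q^*=4q/(4-q)$ exceeds $2q$. Hence the embeddings
\begin{equation}\label{eq:emb}
 \cW^0\subset C^0,\qquad W^{1,q}\subset L^{2q},\qquad L^q\subset W^{-1,2q}
\end{equation}
are compact.

\begin{lemma}\label{lem:hodge}
Let $A$ be a connection of class $\cW^1$ on a smooth bundle over $S^4$. Then
\[
 \cW^1=d_A\cW^0\oplus\ker d_A^\dagger .
\]
The second summand is a closed subspace of $W^{1,q}$, and
$d_A^+:\ker d_A^\dagger\to\cW^2$ is Fredholm.
\end{lemma}

\begin{proof}
Write $A=A_0+\alpha$ with $A_0$ smooth. By \eqref{eq:emb}, the operator
$d_A^\dagger d_A:W^{1,2q}\to W^{-1,2q}$ is a compact perturbation of
$d_{A_0}^\dagger d_{A_0}$, so it is Fredholm of index zero. Its kernel consists of
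the parallel sections. Its range is thus their annihilator, which contains
$d_A^\dagger\cW^1$. This gives the splitting.

If $a\in\cW^1$ and $d_A^\dagger a=0$, then $d_{A_0}a$ and $d_{A_0}^\dagger a$ lie in
$L^q$, so $a\in W^{1,q}$. Finally, add a complement to make the bundle trivial. Then
$d_A^\dagger\oplus d_A^+:W^{1,q}\to L^q\oplus\cW^2$ differs from copies of
$d^\dagger\oplus d^+$ by a compact operator, again by \eqref{eq:emb}. It is
Fredholm by Lemma \ref{lem:meyers}.
\end{proof}

As in \S\ref{sec:index}, it follows that
$D_T=T\oplus d_A^+:\cW^1\to\cW^0\oplus\cW^2$ is Fredholm whenever
$T:\cW^1\to\cW^0$ is bounded and $Td_A-I$ is compact.

\begin{lemma}\label{lem:scales}
Let $V$ be a vector bundle on $\Sigma_B$ whose transition functions are continuous
families of class $\cW^0$. Let $A$ be a continuous family of connections of class
$\cW^1$ on $V$, and let $T$ be a continuous family of operators as above. Then the
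index bundle of $D_T:\cW^1\to\cW^0\oplus\cW^2$ is $\Ind V$.
\end{lemma}

\begin{proof}
Realise $V$ as the range of a family of projections of class $\cW^0$. A uniformly
close family $P$ of Lipschitz projections has a range which is isometric to $V$
through a family of class $\cW^0$. So we may assume that $V$ is the range of $P$.

Put $T_0=\sum_i\rho_iP(I+d^\dagger d)^{-1}d^\dagger$, where the $i$th term is formed
in the $i$th flat chart. By \eqref{eq:emb}, $T_0d_A-I$ is compact for every $A$. By
convexity we may therefore assume that $T=T_0$ and $A=Pd$. Then $T_0$ is also a
gauge fixing on $\cH^1$.

The operators $D_{T_0}$ on the two scales have the same numerical index, as one
sees on a single fibre by deforming to smooth data. Add finitely many sections of
$\cW^0\oplus\cW^2$ to make the operators on the $\cW$ scale surjective. Those on the
$\cH$ scale then have dense and closed range, so they are surjective too. The two
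kernel bundles have equal rank and one contains the other. Hence they coincide.
\end{proof}

\subsection{Configuration spaces}

For $n=1,2$, let $E_n$ be the quaternionic bundle over $S^4$ of rank $n$ and charge
one. Let $\cA_n$ be its space of $\Sp(n)$ connections of class $\cW^1$, and $\cG_n$
its group of gauge transformations of class $\cW^0$. The action of $\cG_n$ on
$\cA_n$ is smooth.

The action is also proper. Suppose that $\gamma_i$ intertwines two convergent
sequences of connections. Locally this reads $d\gamma_i=\gamma_ia_i-a_i'\gamma_i$.
So $\gamma_i$ is bounded in $W^{1,2q}$, a subsequence converges uniformly, and the
equation upgrades this to convergence in $W^{1,2q}$.

Lemma \ref{lem:hodge} and the implicit function theorem now give the slice theorem,
exactly as in \cite[\S4.2]{DK}. Near $[A]$, the quotient $\cA_n/\cG_n$ is a
neighbourhood of zero in $\ker d_A^\dagger$, or in any other invariant closed
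complement of $d_A\cW^0$, modulo the stabiliser of $A$. By density, the slice
through $A$ meets the orbit of a smooth connection $A_0$. Thus a gauge transform
$A'$ of $A$ satisfies $A_0-A'\in\ker d_{A'}^\dagger$, and by Lemma \ref{lem:hodge},
\begin{equation}\label{eq:sob}
 \text{every $A\in\cA_n$ is gauge equivalent to a connection of class $W^{1,q}$.}
\end{equation}

A connection is \emph{irreducible} if its stabiliser is $\{\pm1\}$. All connections
in $\cA_1$ are irreducible, because complex line bundles on $S^4$ are trivial.

An orientation preserving bi-Lipschitz homeomorphism of $S^4$ lifts to a Lipschitz
automorphism of $E_n$. The lift acts on $\cA_n$ by a bounded affine map, and the
action on $\cA_n/\cG_n$ does not depend on the lift. The transition functions of
$\Sigma$ are locally constant, so the quotients associated with its fibres form a
bundle $\cB_n\to Y$ whose irreducible part $\cB_n^*$ is a smooth Banach manifold.
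The space $\cB_1=\cB_1^*$ is connected. The pullback of $\Sigma$ to $\cB_n^*$
carries the universal adjoint bundle $\ad_n$, with its tautological family of
connections.

It is convenient to have slices which do not depend on a chart. Let $A$ be a
connection on a bundle over $\Sigma_y$ which has no parallel sections, or let it be
the trivial connection. Let $\Pi_i$ be the projection onto $d_A\cW^0$ given by Lemma
\ref{lem:hodge} in the $i$th flat chart. Then $\Pi=\sum_i\rho_i(y)\Pi_i$ is again a
projection onto $d_A\cW^0$, and we put
\[
 \cK_A=\ker\Pi .
\]
This complement is gauge equivariant and depends smoothly on $(y,A)$. It embeds
compactly in $L^{2q}$, since each $I-\Pi_i$ maps compactly into $L^{2q}$. When there
are no parallel sections we may take $T=d_A^{-1}\Pi$ in Lemma \ref{lem:scales}. So in
that case $\Ind V$ is the index bundle of the family $d_A^+:\cK_A\to\cW^2$.

Using a partition of unity on $Y$, we approximate $h$ uniformly by a smooth family of
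continuous maps $h_y:\Sigma_y\to\R^5\setminus\{0\}$. With traces taken in the complex
representation, put
\[
 \nu_A=\frac1{8\pi^2}\tr(F_A\wedge F_A),\qquad
 m(y,A)=\int_{\Sigma_y}h_y\,\nu_A\in\R^5 .
\]
The Chern--Weil formula $\int\nu_A=1$ holds on $\cA_n$ by density. We study the
equations for centred instantons,
\begin{equation}\label{eq:Phi}
 \Phi_n(y,A)=\bigl(F_A^+,\ m(y,A)\bigr)=0 .
\end{equation}

Over $\cB_n^*$, the map $\Phi_n$ is a smooth section of a Banach bundle. Its
derivative is $d_A^+$ on $\cK_A$ up to operators of finite rank. Away from the zero
set the derivative depends on a trivialisation, but only through compact operators.
Hence $\Phi_n$ is Fredholm, and over compact sets its index bundle is
\begin{equation}\label{eq:virt}
 TY+\Ind(\ad_n)-\R^5 .
\end{equation}
By \eqref{eq:sphere}, $\Ind(\ad_1)$ has rank $5$. Fibrewise we have
$\ad_2\cong\ad_1\oplus(E_1)_\R\oplus\R^3$, so $\Ind(\ad_2)$ has rank $5+0-3=2$.
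Therefore $\Phi_1$ has index $4$ and $\Phi_2$ has index $1$. The bundles $\ad_n$ are
oriented. By Lemma \ref{lem:formula}(ii), applied over loops, the determinant line
of $\Phi_n$ is orientable on $\cB_n^*$.

\subsection{Compactness}

We use two theorems of Uhlenbeck \cite{Uh} on connections of class $W^{1,q}$, where
$2<q<4$.
\begin{enumerate}[({U}1)]
\item\label{U1} On the unit ball of $\R^4$, a connection with $\|F\|_2$ small has a
gauge $d+a$ with $a\in W^{1,q}$, $d^\dagger a=0$ and
$\|a\|_{W^{1,2}}\lesssim\|F\|_2$.
\item\label{U2} On a compact smooth four-manifold, possibly with boundary, a sequence
of connections with $\|F\|_q$ bounded has a subsequence which converges weakly in
$W^{1,q}$ after gauge transformations.
\end{enumerate}
By \eqref{eq:sob} these apply to our connections.

\begin{lemma}\label{lem:eps}
Let $\Omega$ be the unit ball, and suppose that $F_A^+=0$ on $\Omega$ and that
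$\|F_A\|_{L^2(\Omega)}$ is smaller than a constant depending on $C_0$. Then
$\|F_A\|_{L^q(\frac12\Omega)}\lesssim\|F_A\|_{L^2(\Omega)}$.
\end{lemma}

\begin{proof}
In the gauge \ref{U1} we have $d^\dagger a=0$ and $d^+a=-(a\wedge a)^+$. Let $\eta$ be
a cutoff function in $\Omega$, equal to one on $\frac12\Omega$. Lemma
\ref{lem:meyers} and H\"older's inequality give
\[
 \|\nabla(\eta a)\|_q\lesssim\|a\|_q+\|a\|_4\|\eta a\|_{q^*}
 \lesssim\|F_A\|_2+\|F_A\|_2\|\nabla(\eta a)\|_q .
\]
The last term can be absorbed, and the estimate for $F_A=da+a\wedge a$ follows.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $g_i\to g$ in $L^\infty$ be rough metrics on $S^4$ obeying the bound $C_0$, and
let $A_i\in\cA_n$ satisfy $F_{A_i}^+=0$ with respect to $g_i$. Then along a
subsequence either $A_i$ converges in $\cA_n/\cG_n$, or $\nu_{A_i}$ converges weakly
to a Dirac mass. In particular, the zero set of $\Phi_n$ in $\cB_n$ is compact.
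\end{proposition}

\begin{proof}
As $A_i$ is anti-self-dual, $\nu_{A_i}$ is a probability measure comparable to
$|F_{A_i}|^2dx$. We may assume that $\nu_{A_i}\to\nu$ weakly. We claim that
$\nu(\{x\})$ is an integer for every $x$.

Use stereographic coordinates centred at $x$, and let $r_j\to0$. Along a subsequence,
$\nu_{A_j}\{|z|\le2r_j\}\to\nu(\{x\})$ and $\nu_{A_j}\{r_j\le|z|\le5r_j\}\to0$.
Rescale by $r_j$, which preserves the bound on the conformal structure. By Lemma
\ref{lem:eps}, the curvature tends to zero in $L^q$ on the annulus
$\{2\le|z|\le4\}$. By \ref{U2} the connections subconverge there to a flat one,
which is trivial because the annulus is simply connected. So in suitable gauges
$A_j=d+a_j$ on the annulus, with $a_j\to0$ in $L^{2q}$ and $da_j\to0$ in $L^q$.

Cutting off $a_j$ across the annulus gives a connection on a bundle over $S^4$ which
equals $A_j$ on $\{|z|\le2\}$ and is trivial on $\{|z|\ge4\}$. Its charge is an
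integer, and it differs from $\nu(\{x\})$ by $o(1)$. This proves the claim. Hence
$\nu$ is a Dirac mass or has no atoms.

If $\nu$ has no atoms, then Lemma \ref{lem:eps} on a finite cover bounds $F_{A_i}$ in
$L^q(S^4)$. By \ref{U2} and \eqref{eq:emb} we may assume that $A_i=A_0+a_i$, with
$A_0$ smooth and $a_i$ convergent in $L^{2q}$. With respect to $g$ we have
$F_{A_i}^+\to0$ in $L^q$, so $d_{A_0}^+a_i$ converges in $L^q$. Lemma
\ref{lem:meyers}, applied in an ambient trivial bundle, gives
$\|d_{A_0}a\|_q\lesssim\|d_{A_0}^+a\|_q+\|a\|_q$ for $a\in\cW^1$. Hence $a_i$
converges in $\cW^1$.

For the last assertion, suppose that $y_i\to y$ and that $\nu_{A_i}$ converges to the
Dirac mass at $x$. Then $m(y_i,A_i)\to h_y(x)\ne0$, so this cannot happen on the zero
set of $\Phi_n$.
\end{proof}

\subsection{Perturbations}\label{sec:pert}

We recall the standard finite dimensional reduction. Let $\Phi$ be a smooth Fredholm
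section over a Banach manifold, possibly with boundary, with compact zero set and
oriented determinant line. Choose smooth sections $s_1,\dots,s_k$, defined near
$\Phi^{-1}(0)$, which span the cokernel of the derivative at every zero, and also
that of its restriction to the boundary.

Such sections exist in our setting, because the $L^2$ norm provides cutoff functions.
Indeed, if $O$ is a small closed neighbourhood of a zero $z$ in a chart, then the
compact set $\Phi^{-1}(0)\cap\partial O$ has positive $L^2$ distance from $z$. A
smooth function of this distance with small support, extended by zero outside $O$, is
therefore smooth near $\Phi^{-1}(0)$.

The solutions $(z,t)$ of $\Phi(z)=\sum t_is_i(z)$ near $\Phi^{-1}(0)\times\{0\}$ form
a finite dimensional smooth manifold. After shrinking it, the map $t$ is proper over
a small ball in $\R^k$. The preimage of a small regular value is a compact oriented
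manifold, which we call a \emph{perturbed zero set}. Its tangent bundle is stably the
index bundle of $\Phi$, and its boundary is a perturbed zero set of the restriction of
$\Phi$ to the boundary. When there is no boundary, its oriented bordism class is
independent of the choices and is invariant under homotopies of $\Phi$ with compact
total zero set. For index zero we call this class the \emph{count} of $\Phi$.

\section{Reduction to an index identity}\label{sec:red}

Let $Z\subset\cB_1$ be a perturbed zero set of $\Phi_1$. By Proposition
\ref{prop:compact}, it is a closed oriented smooth four-manifold.

\begin{proposition}\label{prop:degree}
For one of the two orientations of the determinant line, the projection $Z\to Y$ has
degree one.
\end{proposition}

\begin{proof}
Choose the sections $s_i$ so that they also span the cokernels of the fibrewise
derivatives. Then the degree is the count of \eqref{eq:Phi} on a single fibre $S^4$.
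Deform $g_y$ linearly to the round metric. By \ref{A2}, we may also deform $h_y$ to
the inclusion $S^4\subset\R^5$ through maps into $\R^5\setminus\{0\}$. The total zero
set stays compact by Proposition \ref{prop:compact}.

For the round metric, Atiyah, Hitchin and Singer \cite{AHS} show that the equation
$F_A^+=0$ is cut out transversally, and that its solutions modulo gauge form the open
five-ball, on which the conformal group acts transitively. As $[A]$ tends to a
boundary point $x\in S^4$, the measure $\nu_A$ tends to the Dirac mass at $x$. So $m$
extends continuously to the closed ball and is the identity on the boundary. The
count of its zeros is therefore $\pm1$.
\end{proof}

\begin{lemma}\label{lem:lift}
There is a quaternionic line bundle $\E$ on $\Sigma_Z$, with a family of connections
representing the points of $Z$, whose adjoint bundle is $\ad_1$.
\end{lemma}

\begin{proof}
Such a bundle exists locally over $Z$, and the identifications on overlaps are unique
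up to sign. The obstruction to choosing the signs coherently is
$w_2(\ad_1)\in H^2(\Sigma_Z;\Z/2)=H^2(Z;\Z/2)$.

This class can be computed after transporting $\ad_1$ to $Z\times S^4$ by \ref{A2}.
There, couple the Dirac operator of the round sphere to a local lift $\E_\alpha$. The
resulting family is real linear and has index $\pm1$, since the charge is one. Hence
the automorphism $-1$ of $\E_\alpha$ acts as $-1$ on the real determinant line
$\lambda_\alpha$. The bundles $\E_\alpha\otimes\lambda_\alpha$ therefore glue to a
global lift, and $w_2(\ad_1)=0$.
\end{proof}

Since $\E$ has charge one on each fibre, we can write
\[
 c_2(\E)=u+c,\qquad c\in H^4(Z;\Z).
\]
The class $c$ is the unknown mentioned in the introduction.

\begin{proposition}\label{prop:Z}
The manifold $Z$ is spin, and in $H^4(Z;\Q)$ we have
\begin{equation}\label{eq:two}
 p_1(Z)=4\theta-\tfrac43c,\qquad \ch_2(\Ind\E)=\theta+\tfrac23c .
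\end{equation}
\end{proposition}

\begin{proof}
By \ref{A1} and \eqref{eq:virt}, the tangent bundle of $Z$ is stably $\Ind(\ad_1)$.
The bundle $\ad_1$ is spin by Lemma \ref{lem:lift}, so $Z$ is spin by Lemma
\ref{lem:formula}(ii).

With $c_2=c_2(\E)$ we have $c_2^2=2uc$, and hence
\begin{align*}
 \ch\E&=2-c_2+\tfrac1{12}c_2^2=(2-c)-u\bigl(1-\tfrac16c\bigr),\\
 \ch\ad_1&=3-4c_2+\tfrac43c_2^2=(3-4c)-u\bigl(4-\tfrac83c\bigr).
\end{align*}
Lemma \ref{lem:formula}(i) now gives $\ch\Ind\E=\theta+\frac23c$ and
$\ch\Ind(\ad_1)=5+4\theta-\frac43c$.
\end{proof}

To eliminate $c$ we need one more relation. It is the following identity, which we
prove in the next section.

\begin{proposition}\label{prop:id}
We have $\ch_2(\Ind\E)[Z]=0$.
\end{proposition}

\section{The index identity}\label{sec:id}

\subsection{Reducible connections}

\begin{lemma}\label{lem:red}
A reducible connection on $E_2$ splits in a unique way as the sum of connections on two
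quaternionic line bundles. If it is anti-self-dual, then it is gauge equivalent to
$A\oplus d$, where $A\in\cA_1$ and $d$ is the trivial connection.
\end{lemma}

\begin{proof}
Let $\gamma\ne\pm1$ be a parallel gauge transformation. If $\gamma+\gamma^*$ is not a
scalar, then its eigenspaces give a parallel splitting into two lines. Otherwise a
multiple of $\gamma-\gamma^*$ is a parallel complex structure commuting with $\Ha$.
Then $E_2=V\oplus\bar V$ for a complex bundle $V$, and the charge of $E_2$ is even,
which is false.

The two lines have charges $k$ and $1-k$. These differ, so there is no non-zero
parallel map between the lines, and the splitting is unique. An anti-self-dual
connection has non-negative charge, and is flat if the charge is zero. This proves the
last assertion.
\end{proof}

Thus $A\mapsto A\oplus d$ embeds $\cB_1$ in $\cB_2$, and identifies the zeros of $\Phi_1$
with the reducible zeros of $\Phi_2$. The stabiliser of $A\oplus d$ is
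$\{\pm1\}\times\Sp(1)$. By the slice theorem, a tubular neighbourhood of $\cB_1$ in
$\cB_2$ is parametrised by the connections
\begin{equation}\label{eq:block}
 \begin{pmatrix}A&b\\-b^*&d+a\end{pmatrix},\qquad
 a\in\cK_d\otimes\operatorname{Im}\Ha,\quad b\in\cK_A\subset\cW^1(E_1),
\end{equation}
with $a$ and $b$ small, modulo $\cG_1\times\Sp(1)$. Here $\Sp(1)$ acts on $a$ by
conjugation and on $b$ by quaternionic scalars. The connection \eqref{eq:block} is
irreducible exactly when $b\ne0$. Its curvature has the diagonal entries
$F_A-b\wedge b^*$ and $da+a\wedge a-b^*\wedge b$, and the off-diagonal entry
$d_Ab+b\wedge a$.

\subsection{The blow-up}

Write $b=r\beta$ with $r\ge0$ and $\|\beta\|_{L^2(g_y)}=1$. The group
$\cG_1\times\Sp(1)$, modulo its diagonal element $-1$, acts freely on the tuples
$(y,A,a,r,\beta)$. Glue the quotient to $\cB_2^*$ along the set $r>0$. The result is a
Banach manifold $\widehat\cB$ with interior $\cB_2^*$ and boundary $\{r=0\}$. The
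boundary is connected. Indeed, it fibres over the connected space $\cB_1$, with fibres
which are bundles of small balls over the quaternionic projective space of $\cK_A$.

In the collar we divide the off-diagonal equation by $r$. Then $\Phi_2=0$ becomes
\begin{equation}\label{eq:blow}
\begin{aligned}
 F_A^+&=r^2(\beta\wedge\beta^*)^+, &\qquad m&=0,\\
 (da+a\wedge a)^+&=r^2(\beta^*\wedge\beta)^+, &\qquad (d_A\beta+\beta\wedge a)^+&=0,
\end{aligned}
\end{equation}
where $m$ is evaluated on the connection \eqref{eq:block}. These equations are smooth up
to $r=0$. They define a section $\widehat\Phi$ over $\widehat\cB$ which extends $\Phi_2$,
after the corresponding rescaling of the target bundle.

The slices embed compactly in $L^{2q}$. So, modulo compact operators, the derivative of
$\widehat\Phi$ in the collar is the direct sum of the operators $d_A^+$, $d^+$ and $d_A^+$
acting on the variations of $A$, $a$ and $\beta$. Hence $\widehat\Phi$ is Fredholm. It has
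index $1$ and an orientable determinant line, because this is so in the interior.

\begin{lemma}\label{lem:boundary}
The zero set of $\widehat\Phi$ is compact. Consequently, the restriction of $\widehat\Phi$
to $\partial\widehat\cB$ has count zero, for either orientation of its determinant line.
\end{lemma}

\begin{proof}
Consider a sequence of zeros. By Proposition \ref{prop:compact} we may assume that their
images converge in $\cB_2$. If the limit is irreducible, we are done. Otherwise, by Lemma
\ref{lem:red}, we may assume that $(y_i,A_i)\to(y,A)$, $a_i\to0$ and $r_i\to0$.

The operators $\beta\mapsto(d_{A_i}\beta+\beta\wedge a_i)^+$ on $\cK_{A_i}$ converge in
norm to the Fredholm operator $d_A^+$ on $\cK_A$, and they annihilate $\beta_i$. Hence a
subsequence of $\beta_i/\|\beta_i\|_{\cW^1}$ converges in $\cW^1$ to a non-zero limit. After
normalising in $L^2$, we see that $\beta_i$ subconverges too. This proves compactness.

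A perturbed zero set of $\widehat\Phi$ is now a compact oriented one-manifold, and the signed
number of its boundary points is zero. Since $\partial\widehat\cB$ is connected, the
determinant line over it has only two orientations, and they differ by an overall sign.
\end{proof}

\subsection{The count on the boundary}

\begin{proof}[Proof of Proposition \ref{prop:id}]
We compute the count in Lemma \ref{lem:boundary} directly. At $r=0$ the equation for $a$ in
\eqref{eq:blow} says that $d+a$ is anti-self-dual on the trivial bundle. It is therefore flat,
and hence gauge equivalent to $d$. As $a$ is small and lies in a slice, $a=0$. The
linearisation $d^+$ of this equation is invertible by Lemma \ref{lem:meyers}. So we may discard
the variable $a$ together with its equation. What remains is
\[
 \Phi_1(y,A)=0,\qquad d_A^+\beta=0,
\]
where $\beta$ ranges over the quaternionic projective space of $\cK_A$.

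We orient the determinant line by means of the orientation chosen on $\cB_1$ and the
quaternionic structure in the variable $\beta$. This prescription is continuous on all of
$\partial\widehat\cB$, so it is one of the two orientations in Lemma \ref{lem:boundary}. We
perturb the first equation as in \S\ref{sec:red}, so that $(y,A)$ ranges over $Z$.

Over $Z$ we have the quaternionic linear Fredholm family $d_A^+:\cK_A\to\cW^2$ associated with
$\E$. Its index bundle is $\Ind\E$, which has rank zero. Choose a quaternionic subbundle $V_1$
of the target, of finite rank $k\ge1$, which is transverse to the ranges. Let $V_0$ be its
preimage. Then $V_0$ has rank $k$ and $\Ind\E=V_0-V_1$. The count is the Euler number of the
bundle $\operatorname{Hom}_\Ha(\mathcal O,V_1)$ over the quaternionic projective bundle
$\mathbb P(V_0)\to Z$, where $\mathcal O$ is the tautological line.

Put $x=c_2(\mathcal O)$. By the splitting principle, and since $\dim Z=4$, the Euler class is
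$\pm(x^k-x^{k-1}c_2(V_1))$. The same expression with $V_0$ in place of $V_1$ vanishes, because
the inclusion is a nowhere vanishing section of $\operatorname{Hom}_\Ha(\mathcal O,V_0)$. The
class $x^{k-1}$ integrates to $\pm1$ over the fibres, with a sign depending only on $k$. Hence
the count is
\[
 \pm\bigl(c_2(V_0)-c_2(V_1)\bigr)[Z]=\mp\ch_2(\Ind\E)[Z].
\]
It is zero by Lemma \ref{lem:boundary}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:degree} and \ref{prop:Z}, the closed smooth four-manifold $Z$ is spin
and maps to $Y$ with degree one. In particular $\theta[Z]=\theta[Y]$. Proposition \ref{prop:id}
and the second formula in \eqref{eq:two} give $c[Z]=-\frac32\theta[Y]$. The first formula in
\eqref{eq:two} and the signature theorem then give
\[
 3\sigma(Z)=p_1(Z)[Z]=4\theta[Y]+2\theta[Y]=6\theta[Y].
\]
Therefore $\sigma(Z)=2\theta[Y]$.
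\end{proof}

\end{document}
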